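\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\mA}{\mathcal A}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mF}{\mathcal F}
\newcommand{\mH}{\mathcal H}
\newcommand{\mK}{\mathcal K}
\newcommand{\mP}{\mathcal P}
\newcommand{\mS}{\mathcal S^{<0}}
\newcommand{\mT}{\mathcal T}
\newcommand{\mU}{\mathcal U}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\w}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\CPb}{\overline{\mathbb{C}P^2}}
\newcommand{\hq}{/\!/}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Conf}{Conf}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
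\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title[Stability and isotopy on ruled surfaces]{Stability and symplectic isotopy on ruled surfaces, in every chamber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Buse--Li stability conjecture for $\Symp(M,\w)\cap\Diff_0(M)$ on all blow-ups of ruled surfaces, and in fact on all closed symplectic $4$-manifolds with $b^+=1$. The proof rests on a Nakai--Moishezon criterion for arbitrary tamed almost complex structures. We also compute $\pi_0[\Symp(M,\w)\cap\Diff_0(M)]$ for every symplectic form on every ruled surface of genus at least two, minimal or not.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M_g=\Sigma_g\times S^2$, and let $B,F,E_1,\dots,E_n$ be the classes of the section, the fiber and the exceptional spheres in $M_g\#n\CPb$. After scaling, a symplectic class is given by its areas $u=[\mu,1,c_1,\dots,c_n]$ on this basis. For a symplectic form $\w$ in class $u$, put
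\[
G_u=\Symp(M,\w)\cap\Diff_0(M).
\]
Beginning with \cite{AM,M01}, one expects the topology of $G_u$ to change only when a surface of negative square loses or gains positive area. We show that this is always so.

\subsection{Statements of the results}

Let $M$ be any closed connected $4$-manifold with $b^+=1$, and fix a path component $\Omega$ of its space of symplectic forms. For ruled surfaces and their blow-ups, $\Omega$ is unique up to diffeomorphism \cite{LL}. Let $K$ be the canonical class and $\mC$ the set of classes of forms in $\Omega$. Let $\mP\supset\mC$ be the component of $\{u^2>0\}\subset H^2(M;\RR)$ containing $\mC$. We identify homology and cohomology by Poincar\'e duality.

Let $\mS$ be the set of classes $A$ with $A^2<0$ that are represented by a connected embedded surface, symplectic for some form in $\Omega$. Put
\[
\mS_u=\{A\in\mS: u\cdot A>0\},\qquad \cod_A=K\cdot A-A^2 .
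\]
The hyperplanes $A^\perp$, $A\in\mS$, are the \emph{walls}. Two classes $u,u'\in\mC$ lie in the same \emph{chamber} if $\mS_u=\mS_{u'}$.

\begin{conj}[{Buse--Li \cite[Conjecture 1.1]{BL1}}]\label{conj}
On $M_g$ and its blow-ups, the homotopy groups of $G_u$ are constant on each chamber.
\end{conj}

For rational surfaces this is known when the Euler number is at most $12$ \cite{AM,ALLP}; see \cite{AKP} for recent work beyond that range. For $g\geq1$ it is known in the following cases:
\begin{itemize}
\item $n=0$ and $\mu>\lfloor g/2\rfloor$, by McDuff \cite{M01} and Buse \cite{Bu};
\item $n=1$ and $\mu>g$, which is the main theorem of \cite{BL1};
\item $c_1=\dots=c_n=\frac12$ and $\mu>g$, by \cite{BL2}.
\end{itemize}
For other sizes, \cite{BL2} shows that $\pi_0$ and $\pi_1$ do not depend on $\mu>\max(g,n)$. Our main theorem removes all these restrictions.

\begin{thm}\label{main}
Let $b^+(M)=1$ and $u,u'\in\mC$.
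\begin{enumerate}
\item If $\mS_u=\mS_{u'}$, then $G_u$ and $G_{u'}$ are weakly homotopy equivalent. In particular, Conjecture \ref{conj} holds for all $g$, $n$ and $u$.
\item If $\mS_u\subsetneq\mS_{u'}$, let $d=\min\{\cod_A: A\in\mS_{u'}\setminus\mS_u\}$. There are natural maps $\pi_i(G_u)\to\pi_i(G_{u'})$, bijective for $i\le d-3$ and surjective for $i=d-2$. This is sharp: either the map for $i=d-2$ is not injective, or the map for $i=d-1$ is not surjective.
\end{enumerate}
\end{thm}

For irrational ruled surfaces the theorem takes the following concrete form.

\begin{cor}\label{ruled}
Let $M=M_g\#n\CPb$ with $g\ge1$.
\begin{enumerate}
\item The walls are locally finite in $\mP$. For $i\le 2g-3$, the group $\pi_i(G_u)$ does not depend on $\mu$.
\item If $n=0$, the chambers are the intervals $k<\mu\le k+1$, $k\ge0$.
\item If $n=1$, put $\ell(u)=\lceil\mu\rceil+\lceil\mu-c\rceil$. In the region $\mu>c/2$, the chambers are the level sets of $\ell$. If $u,u'$ lie in this region and $\ell(u)<\ell(u')$, then $d=2(g-1+\ell(u))$, so that
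\[
\pi_i(G_u)\cong\pi_i(G_{u'})\qquad\text{for } i\le 2g+2\ell(u)-5 .
\]
\end{enumerate}
\end{cor}

Since $\ell(u)\geq2\lfloor\mu\rfloor$, part (3) improves the range $i\le2\lfloor\mu\rfloor-2g$ of \cite[Theorem 1.2]{BL1}.

Theorem \ref{main} comes from a statement about a single almost complex structure $J$. Let $\mK_J$ be the set of classes of symplectic forms taming $J$. By a \emph{$J$-curve} we mean the image of a simple $J$-holomorphic map from a closed connected Riemann surface. It may be singular.

\begin{thm}\label{NM}
Let $b^+(M)=1$ and let $J$ be tamed by a form in $\Omega$. Then
\[
\mK_J=\{u\in\mP:\ u\cdot C>0\text{ for every $J$-curve $C$ with }C^2<0\}.
\]
\end{thm}

The question of such a Nakai--Moishezon criterion was raised in \cite{LZ,Z17}. Zhang \cite{Z17} proved it for almost K\"ahler structures on $\mathbb CP^2\#k\CPb$ with $k\le9$, and on minimal ruled surfaces with a negative curve.

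Our last result concerns symplectic isotopy. Let $P_k(\Sigma_g)$ be the pure braid group on $k$ strands. Put
\[
\Gamma_k=\ker\big(P_k(\Sigma_g)\to\pi_1(\Sigma_g)^k\big).
\]

\begin{thm}\label{pi0}
Let $M$ be an $S^2$-bundle over $\Sigma_g$, $g\ge2$, blown up at $n\ge0$ points. Let $u$ be any class in $\mC$, and let $k$ be the number of indices $i$ with $u\cdot E_i=\frac12\,u\cdot F$. Then
\[
\pi_0(G_u)\cong\Gamma_k .
\]
Thus $G_u$ is connected if $k\le1$, and $\pi_0(G_u)$ is not finitely generated if $k\ge2$. The same holds for $M_1\#n\CPb$ when $\mu>c_1+\dots+c_n$.
\end{thm}

The case $n=0$ is the symplectic isotopy conjecture for ruled surfaces \cite[Problem 14]{MS17} in genus $g\geq2$. That conjecture was known in genus at most one \cite{AM,M01,SS}, and for $M_g$ when $\mu$ is roughly $g/2$ or larger \cite{M01,Bu}. For rational surfaces, braid groups of the sphere play a similar role \cite{LLW}.

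The case $n=1$ \emph{contradicts} the disconnectedness claims in \cite[Theorem 1.3 and Corollary 1.4]{BL1}. The point-pushing map used there is not homotopic to the identity; see Remark \ref{correction}. The disconnectedness asserted in \cite{BL2} for $c_1=\dots=c_n=\frac12$ does hold when $n\ge2$.

\subsection{Techniques of proofs}

We use the framework of Kronheimer and McDuff \cite{M01}, which reduces stability to comparing spaces of almost complex structures. Earlier work makes the comparison by inflating along embedded curves \cite{M01,Bu,CPP}. It must therefore find enough embedded curves for every non-generic $J$.

We prove instead that one can inflate along any collection of $J$-curves, however singular (Theorem \ref{inflation}). The taming form is not constructed explicitly. It is obtained from Sullivan's duality \cite{Su} between taming forms and closed positive currents. The curves supplied by Seiberg--Witten theory then suffice.

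The two lemmas on currents in Section \ref{s:currents} are modeled on complex analysis. The first is of Skoda--El Mir type, and the closedness statement in it is due to Elkhadhra \cite{El} in the almost complex setting. The second is an analogue of Demailly's regularization \cite{De}. It balances a quadratic angle error against quadratic area growth, as do the estimates in the recent preprint \cite{OA} on Donaldson's tamed-to-compatible question. We prove both lemmas directly and do not use the results of \cite{OA}.

\section{The symplectic cone and its walls}

\subsection{Negative classes}\label{s:facts}

Let $\mA$ be the space of almost complex structures tamed by some form in $\Omega$. It is open and path connected. The forms taming a given $J$ form a convex set, so for $J\in\mA$ they all lie in $\Omega$. Put $g_A=1+\frac12(A^2+K\cdot A)$, so that $\cod_A=2(g_A-1-A^2)$.

Besides Gromov compactness and positivity of intersections, we use the following standard facts \cite{M94,MS12,We}.

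\begin{enumerate}
\item[(F1)] The normalization of a $J$-curve in class $A$ has genus at most $g_A$, with equality exactly when the curve is embedded.
\item[(F2)] A $J$-curve can be perturbed to a symplectic immersion with positive transverse double points, and these can be smoothed. Hence $\mS$ is also the set of classes of $J$-curves of negative square, for $J\in\mA$.
\item[(F3)] For $A\in\mS$, either $\cod_A\ge2$, or $\cod_A=0$ and $A$ is \emph{exceptional}, that is, $A^2=-1$ and $g_A=0$. An exceptional class is represented by a genus zero stable map for every $J\in\mA$. So it has positive area for every $u\in\mC$.
\item[(F4)] Classes in $\mP$ pair positively with nonzero classes in $\overline{\mP}$. Fix a norm on $H_2(M;\RR)$. For each compact $Q\subset\mP$ there is $\eps>0$ such that $-A^2\ge\eps|A|^2$ whenever $A^\perp$ meets $Q$.
\end{enumerate}

\subsection{Walls for irrational ruled surfaces}\label{s:walls}

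Let $M$ be the $n$-point blow-up of a ruled surface $X\to\Sigma=\Sigma_g$ with $g\ge1$, and let $\Omega$ contain the K\"ahler forms. To cover both $S^2$-bundles, let $B\in H_2(X;\mathbb Q)$ be the class with $B^2=0$ and $B\cdot F=1$. Then $K=-2B+(2g-2)F+\sum E_i$.

For each $J\in\mA$, the classes $E_i$ and $F-E_i$ are represented by genus zero stable maps. So is $F$, through any given point. In particular $0<c_i<1$ for $u=[\mu,1,c_1,\dots,c_n]\in\mC$. For $A=pB+qF-\sum m_iE_i$ we have
\begin{equation}\label{adj}
\begin{gathered}
u\cdot A=p\mu+q-\sum m_ic_i,\qquad A^2=2pq-\sum m_i^2,\\
2g_A-2=p(2g-2)+2q(p-1)-\sum m_i(m_i-1).
\end{gathered}
\end{equation}

\begin{lma}\label{classes}
Let $J\in\mA$ and let $C$ be a $J$-curve in class $A$. Then one of the following holds.
\begin{enumerate}
\item \emph{($C$ is vertical.)} We have $p=0$, $C$ is an embedded sphere, and $|m_i|\le1$. For every $u=[\mu,1,c_1,\dots,c_n]$,
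\begin{equation}\label{vert}
u\cdot A=1-\sum\big(\tfrac12m_i(m_i-1)+m_ic_i\big).
\end{equation}
\item \emph{($C$ is horizontal.)} We have $p>0$, $0\le m_i\le p$ and $2q(p-1)\ge\sum m_i(m_i-1)$. If $A^2<0$, then $\cod_A\ge2g$.
\end{enumerate}
\end{lma}

\begin{proof}
The number $p$ is the degree of $C$ over $\Sigma$. If the normalization of $C$ is a sphere, then $p=0$. By \eqref{adj}, $u\cdot A$ is then the right side of \eqref{vert} minus $g_A$. Take $u\in\mK_J$. Each term of the sum is nonnegative, and it exceeds $1$ if $|m_i|\ge2$. Since $u\cdot A>0$, we get $g_A=0$ and $|m_i|\le1$.

Otherwise $C$ is not a component of any genus zero stable map. Intersecting $C$ with the representatives of $E_i$ and $F-E_i$, and with a representative of $F$ through a point of $C$, gives $0\le m_i\le p$ and $p>0$. Kneser's inequality for maps of degree $p$ between surfaces, together with (F1), gives $g_A-1\ge p(g-1)$. The remaining claims follow from this and \eqref{adj}.
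\end{proof}

\begin{lma}\label{walls}
The walls are locally finite in $\mP$. On $M_g$ we have $\mS=\{B-kF:k\ge1\}$. On $M_g\#\CPb$, the set $\mS$ consists of
\[
E,\qquad F-E,\qquad B-kF\ \ (k\ge1),\qquad B-kF-E\ \ (k\ge0),
\]
together with classes with $p\geq 2$. The latter have positive area whenever $\mu>c/2$.
\end{lma}

\begin{proof}
There are finitely many vertical classes. For $p=1$ we have $m_i\in\{0,1\}$, so these walls are locally finite. For $p\ge2$, Lemma \ref{classes} gives $q\ge0$ and
\[
-A^2\le\sum\frac{m_i(p-m_i)}{p-1}\le\frac{np}2 .
\]
This bound is linear in $|A|$, so (F4) gives local finiteness. It also excludes $p\geq2$ when $n=0$.

The listed classes with $p=1$ are the only ones allowed by Lemma \ref{classes}. They occur as sections of the surfaces $\PP(L\oplus\mathcal O)$ and of their blow-ups.

Finally let $n=1$, $p\ge2$ and $\mu>c/2$. Then $u\cdot A>q-c(m-p/2)$. The right side is nonnegative if $m\le p/2$. Otherwise it is at least
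\[
\frac{m(m-1)}{2(p-1)}-m+\frac p2=\frac{(p-m)(p-m-1)}{2(p-1)}\ge0.\qedhere
\]
\end{proof}

\section{Homotopy fibration and general position}\label{s:fib}

For $u\in\mC$ let $\mT_u\subset\Omega$ be the space of forms in class $u$, and put
\[
\mA_u=\{J\in\mA:u\in\mK_J\}.
\]
This is an open subset of $\mA$. The space of tame pairs $(\w,J)$ projects to both $\mT_u$ and $\mA_u$ by weak equivalences \cite{M01}. When $b^+=1$, the space $\mT_u$ is connected \cite{M98,LL}. By Moser's theorem it is then the homogeneous space $\Diff_0(M)/G_u$. So there is a homotopy fibration $G_u\to\Diff_0(M)\to\mA_u$. In terms of homotopy quotients,
\[
\mA_u\hq\Diff_0(M)\simeq BG_u .
\]
An inclusion $\mA_u\subset\mA_{u'}$ therefore induces a map $BG_u\to BG_{u'}$. This defines the maps of Theorem \ref{main}, and gives an exact sequence
\begin{equation}\label{les}
\cdots\to\pi_{i+2}(\mA_{u'},\mA_u)\to\pi_i(G_u)\to\pi_i(G_{u'})\to\pi_{i+1}(\mA_{u'},\mA_u)\to\cdots .
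\end{equation}

In place of a stratification of $\mA_u$, we only need transversality for simple curves \cite{IS,MS12,We}. Consider a generic family of almost complex structures parametrized by a manifold $Q$. The simple curves of genus $h\le g_A$ in class $A$, over all parameters, form a manifold of dimension
\begin{equation}\label{dim}
\dim Q+2h-2-2K\cdot A=\dim Q-\cod_A-2(g_A-h).
\end{equation}

\begin{lma}\label{gp}
Let $\mU\subset\mU'$ be open subsets of $\mA$. Suppose every $J\in\mU'\setminus\mU$ has a $J$-curve whose class satisfies $\cod_A\ge d$. Then the pair $(\mU',\mU)$ is $(d-1)$-connected.
\end{lma}

\begin{proof}
Take a map $(D^j,\partial D^j)\to(\mU',\mU)$ with $j<d$. A small perturbation makes it smooth and generic for all of the countably many pairs $(A,h)$. By \eqref{dim}, its image then lies in $\mU$.
\end{proof}

\section{Stability of the spaces $\mA_u$}

\subsection{Curves and currents}\label{s:currents}

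In this subsection $(M,J)$ is any closed almost complex $4$-manifold with a Hermitian metric. The letter $\kappa$ denotes constants independent of the parameters $\eps$ and $N$ below.

Let $\PP\to M$ be the compact bundle of complex tangent lines. A $2$-form $\alpha$ defines a function on $\PP$ by $\alpha(\zeta)=\alpha(v,Jv)$, where $v\in\zeta$ is a unit vector. For a $1$-form $\beta$, let $|\beta|_\zeta$ be the norm of its restriction to $\zeta$.

For a finite positive Borel measure $\nu$ on $\PP$, write $\langle\nu,\alpha\rangle=\int\alpha(\zeta)\,d\nu$. We call $\nu$ a \emph{positive cycle} if $\langle\nu,d\beta\rangle=0$ for all $1$-forms $\beta$. It then has a class $[\nu]\in H_2(M;\RR)$. For a Borel set $Y\subset M$, let $\nu_Y$ be the part of $\nu$ lying over $Y$.

\begin{lma}[Sullivan \cite{Su}]\label{sullivan}
A class $a$ lies in $\mK_J$ if and only if $a\cdot[\nu]>0$ for every nonzero positive cycle $\nu$.
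\end{lma}

\begin{proof}
Necessity is clear. Suppose $a\notin\mK_J$. In $C^0(\PP)$, the affine space of closed forms in class $a$ misses the open convex cone of positive functions. By Hahn--Banach, there is a nonzero positive measure that is nonpositive on this affine space. It annihilates exact forms, so it is a positive cycle with $a\cdot[\nu]\le0$.
\end{proof}

\begin{lma}\label{split}
Let $\nu$ be a positive cycle and $C$ a $J$-curve. As a current, $\nu_C$ is $\lambda$ times integration over $C$, for some $\lambda\geq0$. In particular, $\nu_{M\setminus C}$ is a positive cycle.
\end{lma}

\begin{proof}
\emph{Step 1: points carry no mass.} In a chart centered at a point $o$, take a $1$-form $\beta$ with linear coefficients such that $d\beta$ tames $J$ at $o$. Let $\chi_\eps(x)=\chi(x/\eps)$, where $\chi$ is a bump function equal to $1$ near $o$. The forms $d(\chi_\eps\beta)$ are uniformly bounded. They equal $d\beta$ at $o$ and tend to zero elsewhere. Dominated convergence gives $\langle\nu_{\{o\}},d\beta\rangle=0$, so $\nu_{\{o\}}=0$.

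\emph{Step 2: an integrability estimate.} Near a smooth point of $C$, choose a submersion $w=x+iy$ with $C=\{w=0\}$ and with $dw$ complex linear at points of $C$. Put $r=|w|$, and shrink the chart so that $r<\frac14$. For a unit vector $v\in\zeta$,
\begin{equation}\label{quad}
|dw|_\zeta^2-2\,(dx\wedge dy)(\zeta)=|dw(Jv)-i\,dw(v)|^2\le\kappa r^2 .
\end{equation}
For small $\eps>0$ put $s=r^2+\eps$ and $L=-\log s\ge1$, and define
\[
\theta_\eps=\frac{x\,dy-y\,dx}{sL},\qquad q_\eps(\zeta)=\frac{|dw|_\zeta}{\sqrt s\,L}.
\]
Then $d\theta_\eps=2H\,dx\wedge dy$, where $H=(\eps L+r^2)/(sL)^2$ satisfies $1/(sL^2)\le H\le 1/s$. Using \eqref{quad}, we get
\[
d\theta_\eps(\zeta)\ge q_\eps^2-\kappa,\qquad|\theta_\eps|_\zeta\le q_\eps .
\]
For a cutoff function $\varphi\geq0$ supported in the chart, it follows that
\[
0=\langle\nu,d(\varphi^2\theta_\eps)\rangle\ge\int(\varphi^2q_\eps^2-\kappa\varphi q_\eps-\kappa)\,d\nu .
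\]
Hence $\int\varphi^2q_\eps^2\,d\nu\le\kappa$. By Fatou's lemma, the function $q_0=|dw|_\zeta/(2r|\log r|)$ is integrable with respect to $\nu_{M\setminus C}$ over compact subsets of the chart.

\emph{Step 3: $\nu_C$ is closed in the chart.} Let $\psi_N=\psi(\log|\log r|-N)$, where $\psi$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then $\psi_N=1$ near $C$, and $\psi_N$ tends to the indicator function of $C$. Moreover $|d\psi_N|_\zeta\le\kappa q_0$ off $C$, and $d\psi_N\to0$ pointwise. For $\beta$ supported in the chart, Step 2 and dominated convergence give
\[
\langle\nu_C,d\beta\rangle=\lim_{N\to\infty}\langle\nu,\psi_N\,d\beta\rangle=-\lim_{N\to\infty}\langle\nu,d\psi_N\wedge\beta\rangle=0 .
\]

\emph{Step 4: conclusion.} Applying Step 3 to $x\beta$ and $y\beta$ shows that $\nu_C$ annihilates $dx\wedge\beta$ and $dy\wedge\beta$. So, away from the singular points, $\langle\nu_C,\alpha\rangle$ depends only on the pullback of $\alpha$ to $C$. Thus $\nu_C$ defines a closed $2$-dimensional current on the smooth part of $C$, which is a connected oriented surface. Such a current is a constant multiple of integration, and the constant is nonnegative by positivity. The finitely many singular points carry no mass, by Step 1.
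\end{proof}

\begin{lma}\label{positive}
If $C$ is a $J$-curve and $\nu$ is a positive cycle with $\nu_C=0$, then $[\nu]\cdot C\ge0$.
\end{lma}

\begin{proof}
We smooth $C$ by averaging nearby copies of it. Choose vector fields $V_1,\dots,V_m$ spanning every tangent space. For $\xi\in\RR^m$ let $\phi_\xi$ be the time-one flow of $\sum\xi_jV_j$. For each $x\in M$, the map $\xi\mapsto\phi_\xi(x)$ is a submersion near $\xi=0$, uniformly in $x$.

Let $b_\eps\le\kappa\eps^{-m}$ be a smooth probability density supported in $\{|\xi|<\eps\}$. The push-forward of $b_\eps\,d\xi$ under $\xi\mapsto\phi_\xi(x)$ is supported in the ball $B(x,\kappa\eps)$, and has density at most $\kappa\eps^{-4}$. Define $\eta_\eps$ by
\[
\int_M\eta_\eps\wedge\alpha=\int b_\eps(\xi)\Big(\int_C\phi_\xi^*\alpha\Big)d\xi
\qquad\text{for all $2$-forms }\alpha .
\]
Let $\tilde C\to M$ be the normalization of $C$. Then $\eta_\eps$ is the fiber integral of $b_\eps\,d\xi$ along the submersion $\{|\xi|<\eps\}\times\tilde C\to M$. So it is a smooth closed $2$-form. It is Poincar\'e dual to $C$ and supported within distance $\kappa\eps$ of $C$. We claim that
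\begin{equation}\label{lower}
\eta_\eps(\zeta)\ge-\kappa\qquad\text{for all }\zeta\in\PP .
\end{equation}

Let $\alpha$ be a $J$-invariant $2$-form such that the symmetric form $h=\alpha(\cdot,J\cdot)$ is positive semidefinite. For tangent vectors $v,v'$ we have
\[
2\alpha(v,v')=h(v,v)+h(v',v')-h(v'-Jv,v'-Jv)\ge-\kappa|\alpha|\,|v'-Jv|^2 .
\]
Take $v=d\phi_\xi(e)$ and $v'=d\phi_\xi(Je)$, where $e$ is a unit vector tangent to $C$. Then $|v'-Jv|\le\kappa|\xi|$. Therefore
\begin{align*}
\int_M\eta_\eps\wedge\alpha&\ge-\kappa\eps^2\int_C\int b_\eps(\xi)\,|\alpha|(\phi_\xi(x))\,d\xi\,d\mathrm{area}(x)\\
&\ge-\kappa\eps^{-2}\int_M|\alpha|(y)\,\mathrm{area}\big(C\cap B(y,\kappa\eps)\big)\,d\mathrm{vol}(y)\ \ge\ -\kappa\int_M|\alpha|\,d\mathrm{vol}.
\end{align*}
The last step uses the bound $\mathrm{area}(C\cap B(y,r))\le\kappa r^2$. This bound also holds near singular points, where each branch has the form $z\mapsto az^k+O(|z|^{k+1})$ with $a\neq0$, to first order in derivatives.

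Now extend a given line $\zeta$ to a local field of complex lines. Take $\alpha$ to be a bump function times the area form of the orthogonal line field. Then $\eta_\eps\wedge\alpha$ is that bump function times $\eta_\eps(\zeta)\,d\mathrm{vol}$. Concentrating the bump function gives \eqref{lower}.

By \eqref{lower}, $[\nu]\cdot C=\langle\nu,\eta_\eps\rangle$ is at least $-\kappa$ times the mass of $\nu$ over the $\kappa\eps$-neighborhood of $C$. As $\eps\to0$ this mass tends to the mass of $\nu_C$, which is zero.
\end{proof}

\subsection{Inflation}

\begin{thm}\label{inflation}
Let $(M,J)$ be a closed almost complex $4$-manifold and let $a_0\in\mK_J$. Let $C_1,\dots,C_m$ be distinct $J$-curves, and let $a=a_0+\sum t_iC_i$ with $t_i\ge0$. If $a\cdot C_i>0$ for all $i$, then $a\in\mK_J$.
\end{thm}

\begin{proof}
Let $\nu$ be a nonzero positive cycle and put $\nu'=\nu_{M\setminus\bigcup C_i}$. Repeated use of Lemma \ref{split} shows that $\nu'$ is a positive cycle and that $[\nu]=[\nu']+\sum\lambda_iC_i$ with $\lambda_i\ge0$. Either $\nu'\ne0$ or some $\lambda_i$ is positive. By Lemma \ref{positive},
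\[
a\cdot[\nu]=a_0\cdot[\nu']+\sum t_i\,C_i\cdot[\nu']+\sum\lambda_i\,a\cdot C_i>0 .
\]
Lemma \ref{sullivan} now gives $a\in\mK_J$.
\end{proof}

We return to the case $b^+=1$. The curves we need come from the following known result.

\begin{thm}[Taubes \cite{Ta}, Li--Liu \cite{LL}; see also \cite{M98}]\label{SW}
Let $b^+(M)=1$. Let $e\in\mP$ be a rational class that is positive on all exceptional classes. For every $J\in\mA$, some positive multiple of $e$ is a sum of classes of $J$-curves.
\end{thm}

Indeed, wall crossing shows that large integral multiples of $e$ have a nonzero Gromov--Taubes invariant, allowing insertions from $H_1(M)$. Gromov compactness then gives curves for every tamed $J$.

\begin{proof}[Proof of Theorem \ref{NM}]
The inclusion $\subset$ is clear. Let $u\in\mP$ be positive on all $J$-curves of negative square. By (F4) it is positive on all $J$-curves. By (F3) it is then positive on all exceptional classes. The walls of exceptional classes are locally finite by (F4), so classes near $u$ are also positive on all exceptional classes.

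The set $u-\mK_J$ is open and has $u$ in its closure. It therefore contains a rational class $e$ to which Theorem \ref{SW} applies. Thus $u=a_0+\sum t_iC_i$, with $a_0\in\mK_J$, $t_i>0$ and $J$-curves $C_i$. Since $u\cdot C_i>0$ for all $i$, Theorem \ref{inflation} gives $u\in\mK_J$.
\end{proof}

The next lemma shows that our sets $\mS_u$ agree with those of \cite{BL1}. For the existence of symplectic surfaces in this generality, see also \cite{DLW}.

\begin{lma}\label{realize}
Let $u\in\mC$ and $A\in\mS_u$. Some $J\in\mA_u$ has an embedded $J$-curve in class $A$.
\end{lma}

\begin{proof}
Choose $J\in\mA$ that makes an embedded symplectic surface $C$ in class $A$ holomorphic, and that is generic away from $C$. Every other $J$-curve is then regular, so its class has $\cod\le0$. If its square is negative, the class is exceptional. By (F3) and Theorem \ref{NM}, $J\in\mA_u$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{ruled}}

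\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{NM} and (F2),
\[
\mA_u=\{J\in\mA:\text{ no class of }\mS\setminus\mS_u\text{ is represented by a $J$-curve}\}.
\]
So $\mS_u=\mS_{u'}$ implies $\mA_u=\mA_{u'}$, and (1) follows from Section \ref{s:fib}.

In case (2) put $\mathcal W=\mS_{u'}\setminus\mS_u$. By (F3), $d\geq 2$. We have $\mA_u\subset\mA_{u'}$, and every structure in the complement has a curve with class in $\mathcal W$. By Lemma \ref{gp}, the pair $(\mA_{u'},\mA_u)$ is $(d-1)$-connected. In view of \eqref{les}, it remains to show that $\pi_d(\mA_{u'},\mA_u)\ne0$. We do this by intersecting with a stratum, as is done for walls of $(-2)$-spheres in \cite{AKP}.

A class in $\mathcal W$ with $\cod=d$ has square at least $-1-d/2$, and its wall meets the segment $[u,u']$. By (F4) there are finitely many such classes. Let $A$ be one of least $u'$-area.

Consider a generic compact family in $\mA_{u'}$ of dimension at most $d+1$. Any curve in this family with nonpositive $u$-area has its class in $\mathcal W$, by (F4) and (F2). By \eqref{dim} and parity, the curve is embedded and its class has $\cod=d$. Now take a Gromov limit of curves in class $A$. Since $u\cdot A\le0$, some component of the limit covers a curve of nonpositive $u$-area. By the choice of $A$, that curve has $u'$-area at least $u'\cdot A$. So it is the whole limit, and it is embedded in class $A$.

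Hence the parametrized moduli space in class $A$ is compact. Since $\mA_u$ has no curves in class $A$, the number of such curves over a generic disc $(D^d,\partial D^d)\to(\mA_{u'},\mA_u)$ is a homotopy invariant modulo $2$. It vanishes on the trivial class.

By Lemma \ref{realize}, some $J\in\mA_{u'}$ has an embedded curve $C$ in class $A$. Any $J$-holomorphic cycle in class $A$ contains $C$, because $A^2<0$, and so equals $C$ for area reasons. Thus, as $J'\to J$, any $J'$-curves in class $A$ converge to $C$. The normal Cauchy--Riemann operator of $C$ acts on a line bundle of negative degree. It is therefore injective, with cokernel of dimension $d$. It follows that the structures near $J$ with an embedded curve in class $A$ form a submanifold of codimension $d$ \cite{IS}. A small generic disc transverse to this submanifold meets it once, and its boundary lies in $\mA_u$ by \eqref{dim}. This disc has odd count, so it is nontrivial.
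\end{proof}

\begin{proof}[Proof of Corollary \ref{ruled}]
Increasing $\mu$ adds only horizontal classes to $\mS_u$. So (1) and (2) follow from Theorem \ref{main} and Lemmas \ref{classes} and \ref{walls}.

For (3), Lemma \ref{walls} lists exactly one class with $p=1$ and square $-j$ for each $j\ge1$. This class has $\cod=2(g-1+j)$, and it has positive area exactly when $j<\ell(u)$. All other classes of $\mS$ have positive area in the region $\mu>c/2$.
\end{proof}

\section{Lefschetz fibrations and the topological colimit}

We keep the notation of Section \ref{s:walls}. Replacing $E_i$ by $F-E_i$ only changes the minimal model $X$. So we may assume that
\[
c_1=\dots=c_k=\tfrac12,\qquad c_i<\tfrac12\quad(i>k).
\]
As a model we take $X=\PP(L\oplus\mathcal O)$, blown up at points $p_i$ of the zero section lying over distinct points $y_i\in\Sigma$. Let $J_0$ be the resulting complex structure on $M$, and $f:M\to\Sigma$ the ruling. Let $Z$ be the union of the singular fibers. Rotation of $L$ gives a holomorphic circle action on $M$.

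\subsection{The colimit and the base of the ruling}

Put $\mA^c_\infty=\bigcup_\mu\mA_{[\mu,1,c]}$, an increasing union. Write $\mA^\circ$ for this space when all $c_i=\frac12$.

If $[\mu_0,1,c^0]\in\mK_J$, then by Lemma \ref{classes} every horizontal $J$-curve has positive area for $[\mu,1,c]$ once $\mu\ge\mu_0+n$. So by Theorem \ref{NM}, $\mA_\infty^c$ consists of those $J\in\mA$ whose vertical curves all have positive area \eqref{vert}. When all $c_i=\frac12$, that area is $1-\frac12\sum m_i^2$. Hence $\mA^\circ$ consists of those $J$ whose vertical curves lie in the classes $F$, $E_i$ and $F-E_i$. In particular $J_0\in\mA^\circ\subset\mA_\infty^c$.

Let $\mH$ be the group of diffeomorphisms that preserve $\Omega$ and act trivially on $H_2(M;\ZZ)$. For a connected $\mH$-invariant open set $\mU\subset\mA$, put
\[
\Pi(\mU)=\pi_1(\mU\hq\mH),\qquad\Pi_0(\mU)=\ker\big(\Pi(\mU)\to\pi_0\mH\big).
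\]
An element of $\Pi(\mU)$ based at $J_0$ is represented by a pair $(\phi,J_t)$, where $\phi\in\mH$ and $J_t$ is a path in $\mU$ from $J_0$ to $\phi_*J_0$. If $\psi_t$ is an isotopy starting at the identity, then $(\psi_1^{-1}\phi,\psi_t^*J_t)$ represents the same element. As in Section \ref{s:fib},
\[
\Pi(\mA_u)=\pi_0(\Symp(M,\w)\cap\mH),\qquad\Pi_0(\mA_u)=\pi_0(G_u).
\]

\begin{lma}\label{reduce}
The map $\Pi_0(\mA^\circ)\to\Pi_0(\mA_\infty^c)$ is onto. Under the hypotheses of Theorem \ref{pi0}, we have $\pi_0(G_u)\cong\Pi_0(\mA^c_\infty)$.
\end{lma}

\begin{proof}
Every structure in $\mA_\infty^c\setminus\mA^\circ$ has a sphere of square at most $-2$. So Lemma \ref{gp} applies with $d=2$, and this gives the first claim.

Every structure in $\mA_\infty^c\setminus\mA_u$ has a horizontal curve with $A^2<0$ and $u\cdot A\le0$. By Lemma \ref{gp}, it suffices to check that $\cod_A\ge4$. For $g\ge2$ this is Lemma \ref{classes}. For $M_1\#n\CPb$, use the original integral basis. If $\cod_A=2$, then $A^2=-1$, so $2pq\geq-1$ and $q\ge0$. But then $u\cdot A\ge p(\mu-\sum c_i)>0$.
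\end{proof}

For $J\in\mA$, call the image of a genus zero stable map in class $F$ a \emph{$J$-fiber}. A $J$-sphere has zero intersection number with $F$, so it lies in any $J$-fiber that it meets. Hence the $J$-fibers partition $M$. Let $\Sigma_J$ be the quotient space. Let $y_i(J)\in\Sigma_J$ be the fiber containing a genus zero stable map in class $E_i$. This fiber is unique because $E_i^2\neq0$.

\begin{lma}\label{base}
The spaces $\Sigma_J$ form an $\mH$-equivariant topological fiber bundle over $\mA$ with fiber $\Sigma$. The $y_i$ are continuous equivariant sections. Over $\mA_\infty^c$, the sections $y_1,\dots,y_k$ are pairwise disjoint.
\end{lma}

\begin{proof}
Fix $J_*\in\mA$. By Zhang \cite[\S3]{Z21}, there is an embedded $J_*$-curve $S$ of genus $g$ with $S\cdot F=1$. By positivity of intersections, every $J_*$-holomorphic genus zero stable map in class $F$ meets $S$ at exactly one point of its domain. The intersection is transverse, and the point is not a node.

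Gromov convergence is smooth near such a point. By compactness, the same therefore holds for all $J$ near $J_*$, and the point where the $J$-fiber through $x$ meets $S$ depends continuously on $(J,x)$. This identifies $\Sigma_J$ with $S$ for $J$ near $J_*$, and gives a local trivialization. The sections $y_i$ are continuous by Gromov compactness. Equivariance is clear.

Now let $J\in\mA^c_\infty$ and $i\ne j$ with $i,j\le k$. Let $\Theta$ be an effective cycle of $J$-spheres in class $E_i$ or $F-E_i$, and let $\Theta'$ be one in class $E_j$. Write $\Theta=P+R$ and $\Theta'=P'+R$, where $P,P',R$ are effective and $P,P'$ have no common component. Both $\Theta$ and $\Theta'$ have area $\frac12$, and their classes differ. So $P$ and $P'$ both have area in $(0,\frac12]$.

The intersection form on $F^\perp$ is negative semidefinite with kernel $\ZZ F$. Hence $P^2,P'^2\le-1$. The identity
\[
-2=(\Theta-\Theta')^2=P^2+P'^2-2P\cdot P'
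\]
now forces $P^2=P'^2=-1$. Modulo $F$, each of $P,P'$ is thus of the form $\pm E_l$, and their difference is $\pm E_i-E_j$. So $P$ is congruent to $\pm E_i$ or $\pm E_j$, and its area is $\frac12$. Therefore $R=0$. Since $\Theta\cdot\Theta'=0$, the cycles $\Theta$ and $\Theta'$ are disjoint.

Cycles in the classes $E_i$ and $F-E_i$ meet, and their sum has class $F$. Any other $J$-sphere is disjoint from this sum, so the two cycles make up the whole fiber $y_i(J)$. Hence $y_j(J)\ne y_i(J)$.
\end{proof}

Let $\Mod_k$ be the mapping class group of $\Sigma$ fixing $y_1,\dots,y_k$. The monodromy of this bundle gives homomorphisms
\[
\rho_k:\Pi(\mA_\infty^c)\to\Mod_k,\qquad\rho_n:\Pi(\mA^\circ)\to\Mod_n,
\]
which are compatible with forgetting points. The Birman map $P_k(\Sigma)\to\Mod_k$ has as kernel the image of $\pi_1\Diff_0(\Sigma)$ \cite{FM}. This is trivial for $g\geq2$, and consists of loops of translations for $g=1$. In both cases it meets $\Gamma_k$ trivially, so we regard $\Gamma_k$ as a subgroup of $\Mod_k$.

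\subsection{The symplectic isotopy problem}

As in \cite{M01,BL1}, we compare with fiber-preserving diffeomorphisms. Near the fiber over each $y_i$, fix holomorphic product coordinates $(z,w)$ on $X$, with $p_i=(0,0)$, in which the circle action rotates $w$. Let $\mD$ be the group of diffeomorphisms of $X$ that
\begin{itemize}
\item preserve the ruling and the orientations of base and fibers, and
\item have the form $(z,w)\mapsto(e^{i\alpha}z,e^{i\beta}w)$, with $\alpha,\beta$ constant, near each of these fibers.
\end{itemize}
These diffeomorphisms lift to $M$. For $\chi\in\mD$ let $h_\chi$ be the induced map of $\Sigma$.

Let $\mF$ be the space of almost complex structures on $M$ that equal $J_0$ near $Z$, make the fibers of $f$ holomorphic, and induce the given orientations on $M$ and on the fibers. It is weakly contractible and $\mD$-invariant. Let $\w$ be K\"ahler for $J_0$ and let $\sigma$ be an area form on $\Sigma$. By Thurston's argument, each $J\in\mF$ is tamed by $\w+tf^*\sigma$ for large $t$. The $J$-fibers are the fibers of $f$, so $\mF\subset\mA^\circ$.

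Joining $J_0$ to $\chi_*J_0$ inside $\mF$ defines a homomorphism
\[
\Lambda:\pi_0\mD\to\Pi(\mA^\circ),\qquad\text{with}\quad\rho_n\Lambda(\chi)=[h_\chi].
\]

\begin{lma}\label{onto}
The map $\Lambda$ is onto.
\end{lma}

\begin{proof}
Any element of $\Pi(\mA^\circ)$ comes from $\Pi(\mA_u)$, where $u=[\mu,1,\frac12,\dots,\frac12]$ and $\mu$ is a large integer. The class $u=-\frac12K+(\mu+g-1)F$ is then ample for $J_0$. Choose a K\"ahler form $\w$ in this class that is invariant under the circle action. Invariance makes the two components of each singular fiber orthogonal. Our element is represented by some $\phi\in\Symp(M,\w)\cap\mH$, together with any path of $\w$-compatible structures from $J_0$ to $\phi_*J_0$.

We first make $\phi$ the identity near $Z$, by a standard argument (see \cite{Ev}). Along the path, the classes $E_i$ and $F-E_i$ are represented by embedded spheres. These give an isotopy from $Z$ to $\phi(Z)$ through symplectic configurations with positive transverse crossings. The crossings can be made orthogonal without moving the ends of the isotopy \cite[Lemma 2.3]{Go}. Since $H^1(Z)=0$, the isotopy is then induced by a Hamiltonian isotopy of $M$. So we may assume that $\phi$ preserves each sphere of $Z$. The group of symplectomorphisms of a sphere fixing a point is connected. So is the group of symplectic automorphisms of its normal bundle that are trivial at that point. By the symplectic neighborhood theorem, we may therefore assume that $\phi$ is the identity near $Z$.

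Now choose the path $J_t$ equal to $J_0$ near $Z$. The $J_t$-fibers outside $Z$ are embedded spheres of square zero. By automatic transversality they form a smooth fibration of $M\setminus Z$, depending smoothly on $t$. It agrees with $f$ near $Z$. By Ehresmann's theorem there is an isotopy $\psi_t$, equal to the identity near $Z$, that carries the fibers of $f$ to the $J_t$-fibers. Then $\psi_1^{-1}\phi\in\mD$ and $\psi_t^*J_t\in\mF$.
\end{proof}

The two obstructions in the next lemma are the action on $\pi_2$ and a secondary Stiefel--Whitney class. Both were studied by Shevchishin \cite{Sh}.

\begin{lma}\label{smooth}
Suppose that $\chi\in\mD$ is smoothly isotopic to the identity of $M$. Then $[h_\chi]\in\Gamma_n$. If moreover $[h_\chi]=1$ in $\Mod_n$, then $\chi$ lies in the identity component of $\mD$.
\end{lma}

\begin{proof}
Write $h=h_\chi$. Lift the isotopy to the universal cover $\tilde M=M\times_\Sigma\tilde\Sigma$, starting at the identity. It ends at a lift $\tilde\chi$ of $\chi$ that commutes with the deck group and acts trivially on $H_2(\tilde M)$. This lift covers a lift $\tilde h$ of $h$.

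The lifts of the sphere $E_i$ are disjoint spheres of square $-1$, so their homology classes are distinct. Hence $\tilde\chi$ preserves each of them, and $\tilde h$ fixes every preimage of every $y_i$. Since $\tilde h$ commutes with the deck group, there is an isotopy from the identity to $h$ whose lift ends at $\tilde h$. (For $g=1$ one may have to compose with a loop of translations.) Under this isotopy each $y_i$ traces a contractible loop. So $[h]\in\Gamma_n$.

Now suppose $[h]=1$. Then $h$ is isotopic to the identity through maps that are rotations near the $y_i$. If $n\ge1$, the lift of this isotopy joins $\tilde h$ to the identity, because it fixes the preimages of $y_1$. If $n=0$, we use the isotopy of the previous paragraph. Lifting the isotopy to $\mD$ by a connection, we reduce to the case $\tilde h=\mathrm{id}$.

By Smale's theorem $\Diff^+(S^2)\simeq SO(3)$, we may further assume that $\chi$ is a gauge transformation of the $SO(3)$-bundle underlying $X$. Since $\pi_2(SO(3))=0$, gauge transformations are classified up to homotopy by a class $\theta\in H^1(\Sigma;\ZZ/2)$. Since $SO(3)/SO(2)$ is simply connected, homotopic gauge transformations in $\mD$ are homotopic within $\mD$. So we may assume that $\chi$ rotates the fibers by a map $r:\Sigma\to S^1$, constant near the $y_i$, whose class reduces to $\theta$. It remains to show that $\theta=0$.

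Let $T$ be the mapping torus of $\chi$ on $M$, with its projection $\pi:T\to\Sigma$. The isotopy identifies $T$ with $M\times S^1$. Because $\tilde h=\mathrm{id}$, the map $\pi$ is homotopic to $f\circ\mathrm{pr}_M$ under this identification. Let $b\in H^1(\Sigma;\ZZ/2)$. The class $f^*b$ is dual to a union of copies of $S^1\times S^2$, on which $w_2(M)$ vanishes. So $w_2(M)\cup f^*b=0$, and hence $w_2(T)\cup\pi^*b=0$.

On the other hand, the section at infinity gives a parallelizable submanifold $\Sigma\times S^1\subset T$. Its normal bundle has
\[
w_2=(\deg L)\,\sigma_0+\theta\cup\tau,
\]
where $\sigma_0$ and $\tau$ generate $H^2(\Sigma;\ZZ/2)$ and $H^1(S^1;\ZZ/2)$. Evaluating $w_2(T)\cup\pi^*b$ on this submanifold gives $\theta\cup b=0$ for all $b$. So $\theta=0$.
\end{proof}

\begin{prp}\label{colimit}
For all $g\ge1$ and all $c$, the map $\rho_k$ restricts to an isomorphism $\Pi_0(\mA_\infty^c)\to\Gamma_k$.
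\end{prp}

\begin{proof}
By Lemmas \ref{onto} and \ref{smooth}, $\rho_n$ maps $\Pi_0(\mA^\circ)$ injectively into $\Gamma_n$.

Blowing up $X$ at a varying configuration of $n$ distinct points gives a smooth family of K\"ahler surfaces, and hence a map $\Conf_n(X)\to\mA\hq\mH$. The configurations lying on distinct fibers form an $(S^2)^n$-bundle over $\Conf_n(\Sigma)$, and they map into $\mA^\circ\hq\mH$. This gives a homomorphism
\[
\mathfrak m:P_n(\Sigma)\to\Pi(\mA^\circ),
\]
and $\rho_n\mathfrak m$ is the Birman map.

Let $\gamma_{ij}\in P_n(\Sigma)$ be a meridian of the diagonal $\{y_i=y_j\}$. It is represented by the boundary of a disc in $\Conf_n(X)$ whose points lie on distinct fibers except at the center. At the center, $p_i$ and $p_j$ are distinct points of one fiber, and the only new vertical curve has class $F-E_i-E_j$. It follows that $\mathfrak m(\gamma_{ij})\in\Pi_0(\mA^\circ)$. It also follows that $\mathfrak m(\gamma_{ij})$ becomes trivial in $\Pi(\mA^c_\infty)$ when $c_i+c_j<1$, that is, when $\max(i,j)>k$.

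The space $\Conf_n(\Sigma)$ is obtained from $\Conf_k(\Sigma)\times\Sigma^{n-k}$ by removing the diagonals with $\max(i,j)>k$. These are irreducible divisors. Hence the map
\[
P_n(\Sigma)\to P_k(\Sigma)\times\pi_1(\Sigma)^{n-k}
\]
is onto, and its kernel is normally generated by the corresponding $\gamma_{ij}$. So the forgetful map $\Gamma_n\to\Gamma_k$ is onto, with this same kernel. The same argument with $k=0$ shows that $\Gamma_n$ is normally generated in $P_n(\Sigma)$ by all the $\gamma_{ij}$.

Therefore $\mathfrak m(\Gamma_n)\subset\Pi_0(\mA^\circ)$, and $\mathfrak m:\Gamma_n\to\Pi_0(\mA^\circ)$ is an isomorphism inverse to $\rho_n$. Consider the composite
\[
\Gamma_n\cong\Pi_0(\mA^\circ)\longrightarrow\Pi_0(\mA^c_\infty)\xrightarrow{\ \rho_k\ }\Mod_k .
\]
The middle arrow is onto by Lemma \ref{reduce}. The composite is the forgetful map onto $\Gamma_k$. We have seen that its kernel is already killed by the middle arrow. This proves the proposition.
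\end{proof}

\begin{proof}[Proof of Theorem \ref{pi0}]
The isomorphism follows from Lemma \ref{reduce} and Proposition \ref{colimit}. The groups $\Gamma_0$ and $\Gamma_1$ are trivial. For $k\ge2$, the group $\Gamma_k$ surjects onto
\[
\Gamma_2=\ker\big(\pi_1(\Sigma\setminus\mathrm{pt})\to\pi_1(\Sigma)\big).
\]
This is the fundamental group of the plane $\tilde\Sigma$ with an infinite discrete set removed, so it is free of infinite rank.
\end{proof}

\subsection{Discussion and remarks}

\begin{rmk}\label{correction}
The proof of disconnectedness in \cite{BL1} moves the blown-up point around an essential loop in $\Sigma_g$, $g\geq2$. It treats the resulting family as a loop of complex structures on a fixed manifold. This family, however, has nontrivial smooth monodromy. The monodromy covers a point-pushing map, and its lift commuting with the deck group permutes the exceptional spheres of $\tilde M$ nontrivially. As in Lemma \ref{smooth}, it is not even homotopic to the identity, so it gives no element of $G_u$.

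By Proposition \ref{colimit}, the colimit of the groups $G_u$ for the one-point blow-up is connected for every $g\ge1$. For $g=1$ this answers a question of \cite{BL1}.
\end{rmk}

\begin{rmk}
The region $\mu\le c/2$ of the one-point blow-up contains further walls. Let $L$ be a line bundle of order $p\geq 2$. Then $\{w^p=1\}\subset\PP(L\oplus\mathcal O)$ is a connected unramified cover of $\Sigma$ in class $pB$. Blowing up a point on it shows that $pB-E\in\mS$. So there are infinitely many walls $\mu=c/p$, and Theorem \ref{main} applies to them as well. For $g=1$ these curves are tori of square $-1$, which give rise to the elliptic twists of \cite{SS}.
\end{rmk}

\begin{rmk}
We have not computed $\pi_0(G_u)$ for $g=1$, $n\geq1$ and $\mu\le\sum c_i$. The example in \cite{SS} shows that Theorem \ref{pi0} needs some restriction there. Also, the sharpness in Theorem \ref{main}(2) concerns the natural comparison map. We do not claim that groups in different chambers are never abstractly homotopy equivalent.
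\end{rmk}

\begin{thebibliography}{ALLP}

\bibitem[AM]{AM} M. Abreu and D. McDuff, \emph{Topology of symplectomorphism groups of rational ruled surfaces}, J. Amer. Math. Soc. 13 (2000), 971--1009.

\bibitem[AKP]{AKP} S. Anjos, J. K\k{e}dra and M. Pinsonnault, \emph{Embedding more than 8 symplectic balls in $\mathbb{C}P^2$}, arXiv:2605.24161.

\bibitem[ALLP]{ALLP} S. Anjos, J. Li, T.-J. Li and M. Pinsonnault, \emph{Stability of the symplectomorphism groups of rational surfaces}, Math. Ann. (2023), arXiv:1911.00961.

\bibitem[Bu]{Bu} O. Buse, \emph{Negative inflation and stability in symplectomorphism groups of ruled surfaces}, J. Symplectic Geom. 9 (2011), 147--160.

\bibitem[BL1]{BL1} O. Buse and J. Li, \emph{Symplectic isotopy on non-minimal ruled surfaces}, arXiv:2010.04616.

\bibitem[BL2]{BL2} O. Buse and J. Li, \emph{Chambers in the symplectic cone and stability of symplectomorphism group for ruled surface}, arXiv:2202.06795.

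\bibitem[CPP]{CPP} P. Chakravarthy, J. Payette and M. Pinsonnault, \emph{$J$-tamed inflation via tame to compatible deformations}, arXiv:2403.19110.

\bibitem[De]{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[DLW]{DLW} J. Dorfmeister, T.-J. Li and W. Wu, \emph{Stability and existence of surfaces in symplectic 4-manifolds with $b^+=1$}, J. Reine Angew. Math. 742 (2018).

\bibitem[El]{El} F. Elkhadhra, \emph{Poincar\'e--Lelong formula, $J$-analytic subsets and Lelong numbers of currents on almost complex manifolds}, Bull. Sci. Math. 138 (2014).

\bibitem[Ev]{Ev} J. D. Evans, \emph{Symplectic mapping class groups of some Stein and rational surfaces}, J. Symplectic Geom. 9 (2011), 45--82.

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

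\bibitem[Go]{Go} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.

\bibitem[IS]{IS} S. Ivashkovich and V. Shevchishin, \emph{Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls}, Invent. Math. 136 (1999), 571--602.

\bibitem[LLW]{LLW} J. Li, T.-J. Li and W. Wu, \emph{Symplectic Torelli groups of rational surfaces}, arXiv:2212.01873.

\bibitem[LL]{LL} T.-J. Li and A.-K. Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001), 331--370.

\bibitem[LZ]{LZ} T.-J. Li and W. Zhang, \emph{Almost K\"ahler forms on rational 4-manifolds}, Amer. J. Math. 137 (2015), 1209--1256.

\bibitem[M94]{M94} D. McDuff, \emph{Singularities and positivity of intersections of $J$-holomorphic curves}, in Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994.

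\bibitem[M98]{M98} D. McDuff, \emph{From symplectic deformation to isotopy}, in Topics in symplectic 4-manifolds, International Press, 1998, 85--99.

\bibitem[M01]{M01} D. McDuff, \emph{Symplectomorphism groups and almost complex structures}, in Essays on geometry and related topics, Monogr. Enseign. Math. 38, 2001, 527--556.

\bibitem[MS12]{MS12} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.

\bibitem[MS17]{MS17} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford University Press, 2017.

\bibitem[OA]{OA} OpenAI, \emph{Taming implies compatibility on four-manifolds}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[Sh]{Sh} V. Shevchishin, \emph{Secondary Stiefel--Whitney class and diffeomorphisms of rational and ruled symplectic 4-manifolds}, arXiv:0904.0283.

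\bibitem[SS]{SS} V. Shevchishin and G. Smirnov, \emph{Elliptic diffeomorphisms of symplectic 4-manifolds}, arXiv:1708.01518.

\bibitem[Su]{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976), 225--255.

\bibitem[Ta]{Ta} C. H. Taubes, \emph{Seiberg--Witten and Gromov invariants for symplectic 4-manifolds}, International Press, 2000.

\bibitem[We]{We} C. Wendl, \emph{Holomorphic curves in low dimensions}, Lecture Notes in Math. 2216, Springer, 2018.

\bibitem[Z17]{Z17} W. Zhang, \emph{The curve cone of almost complex 4-manifolds}, Proc. Lond. Math. Soc. 115 (2017), 1227--1275.

\bibitem[Z21]{Z21} W. Zhang, \emph{Moduli space of $J$-holomorphic subvarieties}, Selecta Math. 27 (2021).

\end{thebibliography}

\end{document}
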